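\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{enumitem}

\newtheorem{introthm}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Pic}{Pic}

\title{Rational curves on real K3 surfaces without real points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14P25 (primary), 14J28, 14N10}

\begin{document}

\begin{abstract}
We show that a real projective K3 surface without real points contains a real
rational curve if and only if it has a conjugation-invariant divisor class whose
square is congruent to $2$ modulo $4$. When the polarization is such a class, a
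Baire generic surface contains infinitely many real rational curves. The Fermat
quartic $x^4+y^4+z^4+w^4=0$ contains none. The proofs use the real period map, the
real Yau--Zaslow argument of V.~Kharlamov and R.~R\u{a}sdeaconu, and a deformation
result for reducible real curves.
\end{abstract}

\maketitle

\section*{Introduction}

By a theorem of F.~Bogomolov and D.~Mumford, published by S.~Mori and
S.~Mukai~\cite{MM} in 1983, every complex projective K3 surface contains a rational
curve. X.~Chen~\cite{Chen} proved that a very general one contains infinitely many,
and X.~Chen, F.~Gounelas and C.~Liedtke~\cite{CGL} extended this to all complex
projective K3 surfaces. If the surface is defined over $\RR$, it can happen that
none of these curves is real. In this article we determine exactly when this
happens for surfaces with empty real part.

\subsection*{Statement of the results}
Let $X$ be a projective K3 surface, and let $c\colon X\to X$ be an anti-holomorphic
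involution without fixed points. We use the following terminology.
\begin{itemize}
\item \emph{Real curves.} A curve $C\subset X$ is \emph{real} if $c(C)=C$.
Irreducibility is always understood over $\CC$, and the \emph{genus} of an
irreducible curve is that of its normalization. A \emph{rational curve} is an
irreducible curve of genus $0$.
\item \emph{Real classes.} Let $\Pic X\subset H^2(X;\ZZ)$ be the Picard group of
the complex surface, and let $\phi=-c^\ast$, so that $\phi[C]=[c(C)]$ for every
curve $C$. A class $\lambda$ is \emph{real} if $\phi(\lambda)=\lambda$.
\item \emph{Odd classes.} A real class $\lambda$ is \emph{odd} if
$\lambda^2\equiv 2\pmod 4$.
\end{itemize}
The adjunction formula shows that the class of a real rational curve is odd. There
is no other obstruction to the existence of such curves.

\begin{introthm}\label{thm:criterion}
For a real projective K3 surface $X$ without real points, the following conditions
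are equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $X$ contains a real rational curve.
\item $X$ contains an irreducible real curve of even genus.
\item $\Pic X$ contains an odd class.
\end{enumerate}
More precisely, every odd class in $\Pic X$ can be written as $[R]+\mu+\phi(\mu)$,
where $R$ is a real rational curve and $\mu\in\Pic X$.
\end{introthm}

The closest earlier result is due to V.~Kharlamov and R.~R\u{a}sdeaconu~\cite{KR}.
They computed the signed number of real rational curves in the primitive linear
system of a generic real K3 surface of Picard number one, and their formula gives
(c)$\Rightarrow$(a) for such surfaces. We reduce Theorem~\ref{thm:criterion} to
their argument by a specialization. Condition~(b) was studied for arbitrary real
varieties without real points by O.~Benoist and O.~Wittenberg~\cite{BW}, who
observed that it fails for some quartic surfaces.

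Next we ask how many real rational curves there are. In Picard number one this is a
question about multiples of the polarization, to which the formula of~\cite{KR}
does not apply. Let $h\in\Pic X$ be a primitive ample real class. The small real
deformations $X_t$ of the pair $(X,h)$ are parameterized by a $19$-dimensional
manifold $T$ (see \S~\ref{sec:periods}), and they have no real points. Recall that
a subset of $T$ is \emph{residual} if it contains a countable intersection of dense
open sets.

\begin{introthm}\label{thm:infinite}
\leavevmode
\begin{enumerate}[label=\textup{(\arabic*)}]
\item If $h^2\equiv2\pmod4$, then $X_t$ contains infinitely many real rational
curves for all $t$ in a residual subset of $T$.
\item If $h^2\equiv0\pmod4$, then $X_t$ contains no real rational curve for $t$ in
a residual subset of $T$, and at least one for $t$ in a dense subset of $T$.
\end{enumerate}
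\end{introthm}

The normalization of a real rational curve on $X$ is isomorphic to the conic
without real points. Let $K$ be the function field of this conic, that is, the
field of fractions of $\RR[x,y]/(x^2+y^2+1)$. Then condition~(a) says that $X$ has
a $K$-point, and Theorem~\ref{thm:infinite} has the following consequence.

\begin{corollary*}
For a residual set of positive definite ternary sextic forms $F$, the $K$-points
are Zariski dense in the surface $w^2+F(x,y,z)=0$. The positive definite quaternary
quartic forms with a non-trivial zero over $K$ form a dense set with residual
complement.
\end{corollary*}

A large Picard number does not force condition~(c). The surface in the next theorem
has Picard number $20$.

\begin{introthm}\label{thm:fermat}
The surface $x^4+y^4+z^4+w^4=0$ in $\PP^3$ contains no irreducible real curve of
even genus. In particular, $-1$ is not a sum of three fourth powers in~$K$.
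\end{introthm}

We do not know whether \emph{every} surface satisfying the conditions of
Theorem~\ref{thm:criterion} contains infinitely many real rational curves.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} describes the cohomology lattice and the periods of real
K3 surfaces without real points.

In Section~\ref{sec:euler} we treat surfaces of Picard number one
(Proposition~\ref{prop:rankone}) and show that a limit of real rational curves
always has a real rational component (Lemma~\ref{lem:limit}).

The following two sections prepare the proof of Theorem~\ref{thm:infinite}. In
Section~\ref{sec:deform} we consider the union of a smooth real rational curve and
two conjugate smooth rational curves. We show that it follows every small real
deformation of the polarized surface while keeping enough singularities to be
rational (Proposition~\ref{prop:deform}). No transversality assumption is needed.
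In Section~\ref{sec:lattice} we use the periods to show that surfaces carrying such
a union, of arbitrarily large degree, are dense in $T$
(Proposition~\ref{prop:dense}).

The three theorems are proved in Section~\ref{sec:proofs}.

\section{Real K3 surfaces without real points}\label{sec:prelim}

We refer to D.~Huybrechts' book~\cite{Huy} for K3 surfaces and their periods, and
to V.~Nikulin~\cite{Nikulin} and A.~Degtyarev, I.~Itenberg and
V.~Kharlamov~\cite{DIK} for the real case. Throughout, $(X,c)$ is a real projective
K3 surface without real points.

\subsection{The lattice}\label{sec:model}
Let $U$ be the hyperbolic plane, with basis $e,f$ such that $e^2=f^2=0$ and
$e\cdot f=1$. Let $M=U\oplus E_8$, where $E_8$ is negative definite. By Nikulin's
classification \cite[\S~3.10]{Nikulin}, all real structures without fixed points
induce the same involution up to isometry, namely the one whose invariant lattice
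is $M(2)$. We may therefore fix an identification
\[
H^2(X;\ZZ)=\Lambda=U\oplus M\oplus M,\qquad \phi(u,x,y)=(u,y,x).
\]
The eigenlattices of $\phi$ are
\[
A=\{(u,x,x)\}\quad\text{and}\quad B=\{(0,x,-x)\},
\]
of signatures $(2,10)$ and $(1,9)$. The real classes are the elements of $A$. Since
$M$ is even, we have $(u,x,x)^2\equiv u^2\pmod4$. Hence
\begin{equation}\label{eq:odd}
(u,x,x)\text{ is odd}\iff u\equiv e+f\pmod{2U}.
\end{equation}
In particular, adding a class of the form $\mu+\phi(\mu)$ to a real class does not
affect whether it is odd.

\subsection{Periods}\label{sec:periods}
Let $h\in\Pic X$ be a primitive ample real class, and let $\mathcal X\to S$ be the
universal local deformation of $(X,h)$. The base $S$ is a complex manifold of
dimension $19$. We take it small enough that $h$ is ample on all fibres, and we
identify the second cohomology of each fibre with $\Lambda$. By universality, $c$
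extends to an anti-holomorphic involution of the family. Let $T\subset S$ be the
fixed locus. After shrinking $S$, each fibre $X_t$ with $t\in T$ is a real K3
surface without real points.

For $t\in T$, the line $H^{2,0}(X_t)$ is spanned by a class
$\omega_B+\mathrm{i}\,\omega_A$ with $\omega_A\in A\otimes\RR$,
$\omega_B\in B\otimes\RR$, $\omega_A\cdot h=0$ and $\omega_A^2=\omega_B^2>0$. By
the local Torelli theorem, the map $t\mapsto([\omega_A],[\omega_B])$ identifies $T$
with an open subset of the product of the hyperbolic spaces associated with the
lattices $A\cap h^\perp$ and $B$. The group $\Pic X_t$ consists of the classes
orthogonal to both $\omega_A$ and $\omega_B$.

\begin{lemma}\label{lem:generic}
Let $N\subset\Lambda$ be a primitive $\phi$-invariant sublattice containing $h$,
and let $T_N=\{t\in T\mid N\subset\Pic X_t\}$. Then $\Pic X_t=N$ for all $t$ in a
residual subset of $T_N$.
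\end{lemma}

\begin{proof}
As $t$ varies in $T_N$, the lines $[\omega_A]$ and $[\omega_B]$ vary in an open
subset of $\PP((A\cap N^\perp)\otimes\RR)\times\PP((B\cap N^\perp)\otimes\RR)$. A
class which is algebraic over a non-empty open subset of $T_N$ is therefore
orthogonal to $N^\perp$, so it lies in $N$. Every other class is algebraic over a
closed nowhere dense subset only.
\end{proof}

\section{Curves in a primitive class}\label{sec:euler}

\subsection{Picard number one}
The proof of the next proposition is that of Kharlamov and
R\u{a}sdeaconu~\cite{KR}, which adapts A.~Beauville's proof~\cite{Beauville} of the
Yau--Zaslow formula. We include it because we make no assumption on the
singularities of the curves. We write $Y(\RR)$ for the real part of a real variety
$Y$, and $\chi$ for the Euler characteristic with compact supports.

\begin{prop}\label{prop:rankone}
If $\Pic X=\ZZ h$, where $h$ is ample and odd, then $|h|$ contains a real rational
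curve.
\end{prop}

We need two lemmas. The first one is well known, cf.~\cite{KR}.

\begin{lemma}\label{lem:birational}
Let $Y$ and $Y'$ be smooth projective real varieties with trivial canonical
bundles. If they are birational over $\RR$, then $\chi(Y(\RR))=\chi(Y'(\RR))$.
\end{lemma}

\begin{proof}
On a common resolution, the two relative canonical divisors coincide. By the change
of variables formula of M.~Kontsevich, J.~Denef and F.~Loeser~\cite{DL}, the
varieties $Y$ and $Y'$ have the same class in the completed Grothendieck ring of
real varieties. The virtual Poincar\'e polynomial of C.~McCrory and
A.~Parusi\'nski~\cite{MP} is a homomorphism from the Grothendieck ring to $\ZZ[z]$.
It sends the affine line to $z$ and a variety of dimension $d$ to a polynomial of
degree at most $d$. So it extends to the completion, with values in
$\ZZ((z^{-1}))$. On a smooth projective variety it equals the Poincar\'e polynomial
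of the real part with $\ZZ/2\ZZ$ coefficients.
\end{proof}

\begin{lemma}\label{lem:jacobian}
Let $C\subset X$ be an irreducible real curve of positive genus, and let $J_C$ be
the variety of torsion-free sheaves of rank one and of some fixed degree on $C$.
Then $\chi(J_C(\RR))=0$.
\end{lemma}

\begin{proof}
Let $\nu\colon\tilde C\to C$ be the normalization, and let $\ell$ be an odd prime.
The surjection $\nu^\ast\colon\Pic^0C\to\Pic^0\tilde C$ has divisible kernel, so it
is surjective on $\ell$-torsion points. As $\ell$ is odd, it is also surjective on
real $\ell$-torsion points. The real part of $\Pic^0\tilde C$ contains a torus of
positive dimension. Hence there is a real point $L\in\Pic^0C$ of order $\ell$ such
that $\nu^\ast L$ is non-trivial.

If $\mathcal F\otimes L\cong\mathcal F$ for some $\mathcal F\in J_C$, then pulling
back to $\tilde C$ and dividing by the torsion shows that $\nu^\ast L$ is trivial.
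Thus $L$ generates a free action of $\ZZ/\ell\ZZ$ on $J_C(\RR)$, and
$\chi(J_C(\RR))$ is divisible by every odd prime.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rankone}]
Write $h^2=2g-2$, so that $g$ is even. All curves in $|h|$ are reduced and
irreducible. Let $J\to|h|$ be their relative compactified Jacobian in degree $g$.
It is a smooth projective holomorphic symplectic variety~\cite{Mukai}. Sending a
general sheaf to the zero scheme of its unique section up to scalars defines a
birational map from $J$ to the Hilbert scheme $X^{[g]}$, see
\cite[\S~1]{Beauville}. This map commutes with the real structures induced by $c$.
Therefore $\chi(J(\RR))=\chi(X^{[g]}(\RR))$ by Lemma~\ref{lem:birational}.

A real finite subscheme of $X$ is supported on pairs $\{x,c(x)\}$, and it is
determined by an arbitrary punctual subscheme at one point of each pair. The
punctual Hilbert scheme of length $k$ has Euler characteristic $p(k)$, the number
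of partitions of $k$. Stratifying by the image of the support in $X/c$, and using
$\chi(X/c)=12$, we obtain
\[
\sum_{n\ge0}\chi(X^{[n]}(\RR))\,z^n=\Bigl(\sum_{k\ge0}p(k)z^{2k}\Bigr)^{12}.
\]
Since $g$ is even, it follows that $\chi(J(\RR))>0$. So some fibre $J_C(\RR)$ of
the semi-algebraic map $J(\RR)\to|h|(\RR)$ has non-zero Euler characteristic. By
Lemma~\ref{lem:jacobian}, the real curve $C$ is rational.
\end{proof}

\subsection{Specialization}
In general, a real rational curve can degenerate to two conjugate curves joined at
a real point. On our surfaces this is impossible.

\begin{lemma}\label{lem:limit}
Let $t_j\in T$ be a sequence converging to the base point, and suppose that each
$X_{t_j}$ contains a real rational curve of class $h$. Then
$h=m[R]+\mu+\phi(\mu)$, where $R\subset X$ is a real rational curve, $m\ge1$ and
$\mu\in\Pic X$.
\end{lemma}

\begin{proof}
The normalizations of the given curves are stable maps of genus $0$, each
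isomorphic to its conjugate. A subsequence converges to a stable map
$\gamma\colon\Sigma\to X$ of genus $0$ and class $h$. Since the space of stable
maps is Hausdorff, $\gamma$ is isomorphic to its conjugate. So there is an
anti-holomorphic automorphism $\tau$ of $\Sigma$, not necessarily an involution,
with $\gamma\circ\tau=c\circ\gamma$.

An odd power of $\tau$ cannot fix a node, because the image of this node would be a
real point of $X$. An automorphism of a finite tree which preserves no edge fixes
exactly one vertex. Hence each odd power of $\tau$ preserves exactly one component
of $\Sigma$, necessarily the component $\Sigma_0$ preserved by $\tau$. It follows
that all other components form orbits of even length, so their total class has the
form $\mu+\phi(\mu)$. The image $R=\gamma(\Sigma_0)$ is invariant under $c$. It
cannot be a point, so it is a real rational curve.
\end{proof}

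\section{Deforming a union of three rational curves}\label{sec:deform}

Over $\CC$, rational curves on general K3 surfaces are often constructed by
deforming reducible curves on special surfaces, see \cite{MM,Chen,BHT}. Over $\RR$
this is not automatic. If the components are tangent, the reducible curve may be a
multiple solution of the deformation problem, and a multiple real solution can
split into non-real ones. We show that some solution stays real in our situation.
The partial smoothing of a tacnode which appears below was studied by L.~Caporaso
and J.~Harris~\cite{CH}.

For a reduced curve $\Gamma$, let $p_a(\Gamma)$ be its arithmetic genus and
$\delta(\Gamma)$ the sum of the $\delta$-invariants of its singular points. We
denote the base point of $T$ by $0$.

\begin{prop}\label{prop:deform}
Let $R,D\subset X$ be smooth rational curves such that $R$ is real, $D$ is not
real, and $R\cap D\ne\varnothing$. Suppose that $\Gamma=R+D+c(D)$ has class $nh$.
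Then for every $t\in T$ close enough to $0$ there is a reduced real curve
$\Gamma_t\subset X_t$ of class $nh$ with $\delta(\Gamma_t)\ge p_a(\Gamma_t)$, and
$\Gamma_t\to\Gamma$ as $t\to0$.
\end{prop}

The curve $\Gamma$ is connected and has three rational components, so
\[
p_a(\Gamma)=\delta(\Gamma)-2.
\]
Since $nh$ is ample, the linear systems $|nh|$ on the fibres of $\mathcal X\to S$
form a projective bundle $\mathcal P\to S$ of relative dimension $p_a(\Gamma)$. Its
real part $\mathcal P(\RR)$ contains $\Gamma$, and $\mathcal P(\RR)\to T$ is a
submersion with fibres of real dimension $p_a(\Gamma)$.

\subsection{Polynomials with many double roots}\label{sec:poly}
Let $a\ge1$. Every monic polynomial $P\in\CC[u]$ of degree $2a$ can be written
uniquely as
\begin{equation}\label{eq:coords}
P=(u^a+s_1u^{a-1}+\dots+s_a)^2+s_{a+1}u^{a-1}+s_{a+2}u^{a-2}+\dots+s_{2a}.
\end{equation}
The numbers $s_j=s_j(P)$ are polynomials in the coefficients of $P$. We identify
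$\CC^{a+1}$ with the space of pairs $z=(w,q)$ of monic polynomials of degrees $a-1$
and $2$, and we set $G_j(z)=s_j(w^2q)$. For $\varepsilon>0$, let
$\varepsilon\ast z$ be obtained by multiplying all roots of $w$ and $q$ by
$\varepsilon$. Then $G_j(\varepsilon\ast z)=\varepsilon^jG_j(z)$.

\begin{lemma}\label{lem:isolated}
The map $G=(G_1,\dots,G_{a+1})\colon\CC^{a+1}\to\CC^{a+1}$ vanishes only at the
origin $(u^{a-1},u^2)$.
\end{lemma}

\begin{proof}
If $G(w,q)=0$, then $P=w^2q$ equals $u^{2a}+\sigma$ with $\deg\sigma\le a-2$. The
polynomial $w$ divides $P$ and $P'$, hence it divides
$uP'-2aP=u\sigma'-2a\sigma$. Since $\deg w=a-1$, we get $u\sigma'=2a\sigma$, and so
$\sigma=0$.
\end{proof}

\subsection{Local equations}
No singular point of $\Gamma$ is real. Choose a set $Z$ containing one point of
each conjugate pair of singular points, including a point $p\in R\cap D$.

Let $x\in Z$. The curve $\Gamma$ has two or three smooth branches at $x$. We order
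them so that, for $x=p$, the first two are $R$ and $D$. Let $a=a_x$ be the
intersection multiplicity of the first two branches. Let $b=b_x$ be the sum of
their intersection multiplicities with the third one, with $b=0$ if there is no
third branch. The $\delta$-invariant of $\Gamma$ at $x$ is $a+b$.

Choose fibrewise holomorphic coordinates $(u,v)$ on $\mathcal X$ near $x$ in which
all branches are graphs over a small closed disk in the $u$-line, meeting only over
$u=0$. Let $\mathcal A$ be the Banach algebra of functions which are continuous on
this disk and holomorphic inside. A curve in $\mathcal P$ close to $\Gamma$ is
given near $x$ by a Weierstrass polynomial $W\in\mathcal A[v]$. All objects defined
in the next two paragraphs depend holomorphically on this curve.

If there is no third branch, set $Q=W$ and $\rho=0$. If there is a third branch
$v=\eta_0(u)$, then for the curve $\Gamma$ the derivative $W_v(\eta_0)$ is $u^b$
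times a unit. By the implicit function theorem, for nearby curves there is a unique
pair $(\eta,\rho)$ close to $(\eta_0,0)$, with $\eta\in\mathcal A$ and $\rho$ a
polynomial in $u$ of degree less than $b$, such that $W(\eta)=\rho$. We define the
monic quadratic polynomial $Q\in\mathcal A[v]$ by
\[
W=(v-\eta)\,Q+\rho.
\]

In both cases, completing the square and applying the preparation theorem gives
\[
Q=(v-\psi)^2-\kappa P,
\]
where $\psi\in\mathcal A$, $\kappa$ is a unit of $\mathcal A$, and $P\in\CC[u]$ is
monic of degree $2a$. For the curve $\Gamma$ itself we have $P=u^{2a}$. Let
$s_{x,j}=s_j(P)$ as in~\eqref{eq:coords}, and let $\rho_x=\rho$.

We collect the following functions into one map $\Phi$, defined near $\Gamma$ in
$\mathcal P$:
\begin{itemize}
\item the $b_x$ coefficients of $\rho_x$, for all $x\in Z$;
\item $s_{x,j}$ with $a_x+1\le j\le 2a_x$, for $x\ne p$;
\item $s_{p,j}$ with $a_p+2\le j\le 2a_p$.
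\end{itemize}
Their number is $\delta(\Gamma)/2-1=p_a(\Gamma)/2$.

\begin{lemma}\label{lem:chart}
The map $(t,\Phi)\colon\mathcal P(\RR)\to T\times\CC^{p_a(\Gamma)/2}$ is a local
diffeomorphism at $\Gamma$.
\end{lemma}

\begin{proof}
The dimensions agree. So it suffices to show that a real tangent vector to $|nh|$
at $\Gamma$ is zero if it lies in the kernel of $d\Phi$. We denote derivatives along
this vector by a dot.

By adjunction, the tangent space $H^0(\Gamma,\mathcal O_\Gamma(\Gamma))$ embeds in
the space of meromorphic $1$-forms on the normalization of $\Gamma$. Near $x$, the
form $\alpha$ corresponding to our vector is the restriction of
$k\,\dot W\,du/W_v$, where $k\,du\wedge dv$ is the holomorphic $2$-form of $X$, up
to sign. Since $\dot\rho=0$, on the third branch we have $\dot W/W_v=-\dot\eta$,
which is regular. On the first two branches we have
\[
\frac{\dot W}{W_v}=\frac{\dot Q}{Q_v}
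=-\dot\psi-\frac{\dot\kappa\,u^{2a}+\kappa\dot P}{2(v-\psi)}.
\]
On these two branches $v-\psi$ takes opposite values, each equal to $u^a$ times a
unit. If $x\ne p$, then $\dot P$ is divisible by $u^a$. If $x=p$, then $\dot P$ is
divisible by $u^{a-1}$.

Thus $\alpha$ is regular at the points of $Z$, except possibly for simple poles at
$p$ on $R$ and on $D$, with opposite residues. Because our vector is real, the
conjugate statement holds at the points of $c(Z)$. In particular, on
$D\cong\PP^1$ the form $\alpha$ has at most one pole, which is simple. So it
vanishes on $D$, and likewise on $c(D)$. Its residues on $R$ are then zero, so it
vanishes on $R$ as well.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:deform}]
Let $a=a_p$. By Lemma~\ref{lem:chart}, for small $t\in T$ and small
$z=(w,q)\in\CC^{a+1}$ there is a unique real curve $\Gamma(t,z)\subset X_t$ close
to $\Gamma$ for which $s_{p,j}=G_j(z)$ when $a+2\le j\le2a$, and for which all
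other components of $\Phi$ vanish. Let $H_j(t,z)$ be the value of $s_{p,j}$ on this
curve. It is a smooth function of $t$ and of $G_{a+2}(z),\dots,G_{2a}(z)$, and it
vanishes when these do. We claim that the system
\begin{equation}\label{eq:system}
G_j(z)=H_j(t,z),\qquad 1\le j\le a+1,
\end{equation}
has a solution $z(t)$ which tends to $0$ with $t$.

For $t=0$ take $z=0$. Otherwise put $\varepsilon=|t|^{1/(a+2)}$, where the norm is
taken in a local chart, and substitute $z=\varepsilon\ast\zeta$ with
$|\zeta|\le1$. Then $H_j(t,z)=O(\varepsilon^{a+2})$, and \eqref{eq:system} takes
the form
\[
G_j(\zeta)=\varepsilon^{-j}H_j(t,\varepsilon\ast\zeta),\qquad 1\le j\le a+1.
\]
The right-hand side is continuous in $\zeta$ and uniformly $O(\varepsilon)$. By
Lemma~\ref{lem:isolated}, the holomorphic map $G$ has a single zero, so it has
positive topological degree on the unit ball with respect to $0$. A small
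perturbation of $G$ therefore has a zero in this ball. This proves the claim.

Let $\Gamma_t=\Gamma(t,z(t))$. This curve is reduced because it is close to
$\Gamma$. Near a point $x\in Z$ different from $p$, we have $\rho=0$ and $P$ is a
square. So $\Gamma_t$ is a union of graphs there, and its $\delta$-invariants add
up to $a_x+b_x$. Near $p$ we have $\rho=0$ and $P=w^2q$. The $\delta$-invariants of
the curve $(v-\psi)^2=\kappa w^2q$ add up to at least $\deg w=a_p-1$, and the third
branch contributes $b_p$. Since $\Gamma_t$ is real, the same counts hold near the
points of $c(Z)$. Hence
$\delta(\Gamma_t)\ge\delta(\Gamma)-2=p_a(\Gamma_t)$.
\end{proof}

\section{Construction of special surfaces}\label{sec:lattice}

In this section $h$ is odd. We find surfaces to which
Proposition~\ref{prop:deform} applies.

\begin{prop}\label{prop:dense}
For every integer $n_0$, the points $t\in T$ with the following property are dense
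in $T$. The surface $X_t$ contains a smooth real rational curve $R$ and a smooth
non-real rational curve $D$ meeting $R$, such that $R+D+c(D)$ has class $nh$ with
$n>n_0$, and no sum of one or two of these three curves has its class in $\ZZ h$.
\end{prop}

Fix a point of $T$, with period $([\omega_A],[\omega_B])$. By a \emph{root} we mean
a class of square $-2$. We first construct the class of $R$, then the difference of
the classes of $D$ and $c(D)$.

Write $h=(u,x,x)$, and choose a surjective homomorphism $\theta\colon M\to\ZZ$ with
$\theta(x)=0$. We view $\theta$ as a linear form on $A$ by applying it to the
second coordinate, and we denote its kernel by $A'\subset A$. The lattice $A'$ has
rank $11$ and contains $U$ and $h$. The orthogonal complement of $h$ and $\omega_A$
in $A\otimes\RR$ is negative definite of dimension $10$. So there is a vector
$\nu\in A'\otimes\RR$ orthogonal to $h$ and $\omega_A$ with $\nu^2=-h^2$.

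\begin{lemma}\label{lem:r}
There is a sequence of roots $r\in A$ with $\theta(r)=\pm1$ such that
$r\cdot h\to+\infty$ and $r/(r\cdot h)\to(h+\nu)/h^2$.
\end{lemma}

\begin{proof}
Choose $y\in M$ with $\theta(y)=1$. Then $r_1=(e-(1+y^2)f,\,y,\,y)$ is a root with
$\theta(r_1)=1$. The quadric of isotropic lines in $A'\otimes\RR$ is irreducible
and has the smooth rational point $[f]$, so its rational points are dense in its
smooth real locus. The point $[h+\nu]$ belongs to this locus, because
$(h+\nu)\cdot h\ne0$. Hence it is a limit of points $[\xi]$, where $\xi\in A'$ is
isotropic and $r_1\cdot\xi\ne0$.

Given such a vector $\xi$, choose $v\in A'$ with $v\cdot\xi=0$ and $v^2\neq0$. For
every $j\in\ZZ$, the Eichler transform
\[
r_1+j(r_1\cdot\xi)\,v-j(r_1\cdot v)\,\xi-\tfrac12j^2v^2(r_1\cdot\xi)\,\xi
\]
is a root on which $\theta$ equals $1$. As $j\to\infty$, these roots tend to
infinity and the lines they span tend to $[\xi]$. It remains to take a diagonal
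sequence and to adjust the signs.
\end{proof}

\begin{lemma}\label{lem:m}
There is a constant $C$ with the following property. Let $x'\in M\setminus2M$, and
let $N<0$ be an integer with $N\equiv x'^2\pmod4$. Then there is a primitive vector
$m\in M$ with $m\equiv x'\pmod{2M}$, $m^2=N$ and $|(0,m,-m)\cdot\omega_B|\le C$.
\end{lemma}

\begin{proof}
We use two classical facts. First, for $L=E_8$ and for $L=M$, the group
$\mathrm O(L)$ acts transitively on the non-zero classes in $L/2L$ having a given
square modulo $4$. Second, every negative even integer is the square of a primitive
vector of $E_8$.

For each of the finitely many non-zero classes in $M/2M$, we can thus fix a
decomposition $M=U\oplus E_8$ in which this class comes from $E_8$. Take the
decomposition for the class of $x'$, and let $e'$ be an isotropic basis vector of
its summand $U$. There is a primitive vector $m_0\in E_8$ with $m_0^2=N$ and
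$m_0\equiv x'\pmod{2M}$. All vectors $m=m_0+2je'$ with $j\in\ZZ$ are primitive and
have the required square and residue. Since $B$ is hyperbolic, the product
$(0,e',-e')\cdot\omega_B$ is non-zero. For a suitable $j$, its absolute value
bounds that of $(0,m,-m)\cdot\omega_B$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dense}]
\emph{The classes.}
Let $r$ run through the sequence of Lemma~\ref{lem:r}, and put $k=r\cdot h$. Choose
an odd integer $n$ with $nh^2=3k+O(1)$. Both $nh$ and $r$ are odd, so by
\eqref{eq:odd} we have $nh-r=(2u',x',x')$ for some $u'\in U$ and $x'\in M$. Since
$\theta(x')=\mp1$, we have $x'\notin2M$. The number
\[
N=-4-2u'^2-x'^2=-4-\tfrac12(nh-r)^2
\]
is congruent to $x'^2$ modulo $4$. It is negative for large $k$, because
$(nh-r)^2\sim3k^2/h^2$. Take $m$ as in Lemma~\ref{lem:m}, and define
\[
d=\Bigl(u',\ \frac{x'+m}2,\ \frac{x'-m}2\Bigr),\qquad b=d-\phi(d)=(0,m,-m).
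\]
Then $d^2=-2$ and $r+d+\phi(d)=nh$. It follows that
\[
l:=d\cdot h=k+O(1),\qquad r\cdot d=\tfrac12nk+1>0,\qquad b^2\sim-3k^2/h^2.
\]

The lattice $\Lambda'$ generated by $h$, $r$ and $d$ is $\phi$-invariant. It is
also primitive. Indeed, let $\lambda\in\Lambda\cap(\Lambda'\otimes\QQ)$. Then
$\lambda-\phi(\lambda)\in\ZZ b$, because $b$ is primitive. After subtracting a
multiple of $d$ we may assume that $\lambda\in A\cap(\QQ h+\QQ r)$. After
subtracting a multiple of $r$ we may assume that $\theta(\lambda)=0$, and then
$\lambda\in\ZZ h$.

\emph{The surfaces.}
Let $r_0=r-(k/h^2)h$. By Lemma~\ref{lem:r}, the vectors $r_0/k$ converge to
$\nu/h^2$, which has negative square and is orthogonal to $\omega_A$. Hence the
orthogonal projection of $\omega_A$ to $r_0^\perp$ tends to $\omega_A$. Since
$b\cdot\omega_B$ is bounded and $b^2\to-\infty$, the orthogonal projection of
$\omega_B$ to $b^\perp$ tends to $\omega_B$. So for large $k$, the set
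$T_{\Lambda'}$ meets any given neighbourhood of the chosen point of $T$. By
Lemma~\ref{lem:generic}, this neighbourhood contains a point $t$ with
$\Pic X_t=\Lambda'$.

\emph{The curves.}
By the Riemann--Roch theorem, $r$ and $d$ are effective on $X_t$. We show that they
are classes of irreducible curves if $k$ is large. Every $\lambda\in\Lambda'$ can
be written as
\[
\lambda=\alpha h+\beta r_0+\gamma b,\qquad
\alpha\in\QQ,\quad(\beta,\gamma)\in\ZZ^2\cup(\ZZ+\tfrac12)^2.
\]
We call $(\beta,\gamma)$ the \emph{type} of $\lambda$ and $\lambda\cdot h$ its
\emph{degree}. The types of $r$, $d$ and $\phi(d)$ are $(1,0)$,
$(-\frac12,\frac12)$ and $(-\frac12,-\frac12)$. If $\lambda$ is the class of an
irreducible curve, then $\lambda^2\ge-2$, that is,
\begin{equation}\label{eq:degree}
\frac{(\lambda\cdot h)^2}{h^2}\ \ge\ \beta^2|r_0^2|+\gamma^2|b^2|-2.
\end{equation}
Equality holds in \eqref{eq:degree} for $r$ and for $d$. Since $|b^2|>|r_0^2|$ for
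large $k$, every irreducible curve of non-zero type has degree at least
$\min(k,l)$.

Both $k$ and $l$ are smaller than $2\min(k,l)$. So an effective divisor of class
$r$ or $d$ has exactly one component of non-zero type, and this component has
multiplicity one. It has the same type as the whole divisor. By \eqref{eq:degree}
its degree is at least that of the divisor, so there is no other component.

Thus $r$ and $d$ are the classes of smooth rational curves $R$ and $D$. Each of
them is the only curve in its class, so $R$ is real and $D$ is not. Finally, no sum
of one or two of the three types above is zero, and $n\to\infty$ with $k$.
\end{proof}

\section{Proof of the theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
It is clear that (a) implies (b). Let $C$ be an irreducible real curve of even
genus $g$. Its singular points come in conjugate pairs, so $\delta(C)$ is even.
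Then $C^2=2(g+\delta(C))-2\equiv2\pmod4$, and (b) implies (c).

It remains to prove the last assertion, which contains the implication
(c)$\Rightarrow$(a). Let $\lambda\in\Pic X$ be odd, and let $h_0$ be an ample real
class. For large $j$ the class $\lambda+2jh_0$ is ample and odd. So it is an odd
multiple of a primitive, ample and odd class $h$. Consider the family
$\mathcal X\to S$ for this class. By Lemma~\ref{lem:generic}, the base point is a
limit of points $t\in T$ with $\Pic X_t=\ZZ h$. Proposition~\ref{prop:rankone} and
Lemma~\ref{lem:limit} give $h=m[R]+\mu+\phi(\mu)$ with $R\subset X$ a real rational
curve. The integer $m$ is odd by \eqref{eq:odd}. Since twice a real class $\mu'$
equals $\mu'+\phi(\mu')$, the class $\lambda-[R]$ has the required form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
By Lemma~\ref{lem:generic}, the set $T^\circ=\{t\in T\mid\Pic X_t=\ZZ h\}$ is
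residual.

(1) Fix $n_0$, and let $t$ and $\Gamma=R+D+c(D)$ be as in
Proposition~\ref{prop:dense}. We apply Proposition~\ref{prop:deform} with $t$ as
the base point, and obtain real curves $\Gamma_{t'}\subset X_{t'}$ for $t'$ near
$t$. We claim that $\Gamma_{t'}$ is irreducible if $t'\in T^\circ$ is close enough
to $t$. Otherwise there is a sequence $t'\to t$ along which $\Gamma_{t'}$ has a
component of class $n'h$, for some fixed $n'$ with $0<n'<n$. A subsequence of these
components converges to an effective divisor of class $n'h$ contained in $\Gamma$.
This contradicts the choice of $\Gamma$.

An irreducible curve with $\delta\ge p_a$ is rational. Since the points $t$ are
dense, we obtain a dense open set $V(n_0)\subset T$ such that for all
$t'\in V(n_0)\cap T^\circ$ the surface $X_{t'}$ contains a real rational curve of
class $nh$ for some $n>n_0$. The intersection of $T^\circ$ and all the sets
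$V(n_0)$ is the required residual set.

(2) For $t\in T^\circ$ there is no odd class in $\Pic X_t$, and
Theorem~\ref{thm:criterion} applies. Now consider any point of $T$, with period
$([\omega_A],[\omega_B])$. Choose a non-zero vector $\nu\in A\otimes\RR$ orthogonal
to $h$ and $\omega_A$; it has negative square. The odd classes contain a coset of
$2A$, so there is a sequence of odd classes $\lambda$ whose directions converge to
that of $\nu$. The orthogonal projections of $\omega_A$ to
$\langle h,\lambda\rangle^\perp$ converge to $\omega_A$. Together with $\omega_B$,
they define points $t\in T$ with $\lambda\in\Pic X_t$. We conclude again by
Theorem~\ref{thm:criterion}.
\end{proof}

\begin{proof}[Proof of the Corollary]
Among the positive definite forms, those defining a non-singular surface are open
and dense. These surfaces are real K3 surfaces without real points, with $h^2=2$
for sextics and $h^2=4$ for quartics. In both cases the local classifying map from
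the space of complex forms to $S$ is a submersion. Hence so is its restriction from
real forms to $T$. Preimages of dense sets and of residual sets under a submersion
are dense and residual, respectively. It remains to apply
Theorem~\ref{thm:infinite}, noting that a union of infinitely many curves is
Zariski dense in an irreducible surface.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fermat}]
Let $X$ be the Fermat quartic. Squaring the coordinates maps $X$ to the quadric
$x^2+y^2+z^2+w^2=0$. Composing with one of the two rulings of this quadric, we get
a morphism
\[
\pi\colon X\to\PP^1,\qquad
\pi=\frac{x^2+\mathrm{i}y^2}{z^2+\mathrm{i}w^2}
=-\frac{z^2-\mathrm{i}w^2}{x^2-\mathrm{i}y^2}.
\]
The two expressions show that $\pi\circ c=-1/\bar\pi$. So $\pi$ intertwines $c$
with the antipodal map of $\PP^1$. Let $E\in\Pic X$ be the class of a fibre of
$\pi$.

Up to a permutation of the coordinates, each of the $48$ lines on $X$ is given by
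$x=\zeta y$, $z=\zeta'w$ with $\zeta^4=\zeta'^4=-1$. Squaring maps it with degree
two onto a line of the quadric. Hence its intersection number with $E$ is $0$ or
$2$. By a theorem of M.~Mizukami, the $48$ lines generate $\Pic X$ over $\ZZ$
(see~\cite{Degt}). Therefore $E\cdot C$ is even for every curve $C\subset X$.

Suppose that $R\subset X$ is a real rational curve. Its normalization is a sphere
on which $c$ acts as the antipodal map, and $\pi$ restricts to a map of spheres
commuting with the antipodal maps. By Borsuk's theorem such a map has odd degree.
So $E\cdot R$ is odd, a contradiction. Thus $X$ contains no real rational curve,
and by Theorem~\ref{thm:criterion} it contains no irreducible real curve of even
genus. Finally, a representation of $-1$ as a sum of three fourth powers in $K$
would define a $K$-point of $X$.
\end{proof}

\end{document}
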